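# The sum-of-squares value of sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine what the sum-of-squares (SoS) hierarchy can certify about a random $d$-regular graph, for every fixed $d\ge3$ and every local objective. From a large constant degree up to degree $\delta n$, the SoS value is within $\varepsilon$ of a single constant: the optimum over Ramanujan processes on the $d$-regular tree. The lower bound follows from a deterministic theorem, which turns local marginals satisfying the Kesten–Stigum stability condition into a pseudo-expectation of linear degree. This gives linear-degree lower bounds with sharp leading constants for Max-Cut, independent set and near-colouring. On Erdős–Rényi graphs it gives linear-degree lower bounds up to the Kesten–Stigum threshold.

## 1. Introduction

Musipatla, O'Donnell, Schramm and Wu [MOSW], extending [MS, DMOSS], found the value of the basic semidefinite program for a wide class of sparse random 2CSPs. Their motivation was to locate the best bound that an efficient algorithm can certify. The basic program is only degree 2 of the SoS hierarchy. For graphs of constant average degree, the best previous results on higher levels are as follows.

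* Mohanty, Raghavendra and Xu [MRX] proved a degree-4 lower bound for Max-Cut on random regular graphs.
* Kothari, Potechin and Xu [KPX] showed that, for constant $D$ and large $d$, the degree-$D$ value for independent set in $G(n,d/n)$ is $\Omega(n/(\sqrt d\,D^4))$.
* Stability of belief propagation is conjectured to imply hardness [KZ, DKMZ]; see [LMR] for algorithms in the unstable case. The matching semidefinite lower bounds [BMR, BBKMW, KY] have degree 2 in the labels.
* Kunisky and Yu [KY] conjectured that no efficient certificate beats the value attained on a Ramanujan graph. Nagda, Raghavan and Thakurta [NRT] found better such graphs, and better certificates, for $d=3,4$.

The known linear-degree lower bounds for random CSPs [Gri, Sch, BCK, KMOW] need constraints that support a pairwise uniform distribution, so they say nothing about Max-Cut. Higher-degree SoS lower bounds for constant-degree random regular graphs are listed as open in [Yu].

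### Results

Fix a finite alphabet $\Sigma$. A function on $\Sigma^V$ has *degree at most $D$* if it is a sum of functions of at most $D$ coordinates. A *degree-$D$ pseudo-expectation* is a linear functional $\tilde{\mathbb E}$ on such functions with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}f^2\ge0$ whenever $\deg f\le D/2$.

A *local function* $\Phi$ assigns to a vertex $v$ a number $\Phi_v(x)$ that depends only on the isomorphism type of the labelled ball of some fixed radius around $v$. For an $n$-vertex graph $G$, let $\mathrm{SoS}_D(G,\Phi)$ be the supremum of $\tilde{\mathbb E}\frac1n\sum_v\Phi_v$ over degree-$D$ pseudo-expectations.

Put $\lambda_d=2\sqrt{d-1}$. An automorphism-invariant random labelling $\mu$ of the $d$-regular tree $\mathbb T_d$ is a *Ramanujan process* (compare [BSV]) if, for every local function $F$ and adjacent vertices $u,v$,
$$|\mathrm{Cov}(F_u,F_v)|\le\frac{\lambda_d}{d}\,\mathrm{Var}(F_u).\tag{1}$$
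Let $\mathrm{Ram}_d(\Phi)$ be the maximum of $\mathbb E_\mu\Phi_v$ over Ramanujan processes. It is attained because (1) is weakly closed.

**Theorem 1.** Fix $d\ge3$, a local function $\Phi$ and $\varepsilon>0$. There are $D_0$ and $\delta>0$ such that, with high probability (whp), a uniformly random $d$-regular graph $G$ on $n$ vertices satisfies
$$|\mathrm{SoS}_D(G,\Phi)-\mathrm{Ram}_d(\Phi)|\le\varepsilon\qquad\text{for all }D_0\le D\le\delta n.$$

**Corollary 2.** The limiting value $\mathrm{Ram}_d$ has the following properties.

(a) For Max-Cut, as a fraction of the edges, it lies between $\frac12+\frac{\sqrt{d-1}-1}{d}$ and the basic SDP value $\frac12+\frac{\sqrt{d-1}}d$. It equals the SDP value if and only if $d-1$ is an odd square.

(b) For independent set, as a fraction of the vertices, it lies between $\frac{\lfloor\lambda_d\rfloor}{d+\lfloor\lambda_d\rfloor}$ and $\frac{\lambda_d}{d+\lambda_d}$. Here Theorem 1 holds with the constraints $x_ux_v=0$ imposed exactly.

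(c) For the fraction of properly coloured edges with $k\ge3$ colours, it equals $1$ if $d\le(k-1)(4k-5)$. It is less than $1$ if $d\ge4(k-1)^2$.

(d) For Max-Cut and independent set, it is at least the optimum on any $d$-regular Ramanujan graph.

The true values in (a) and (b) are about $\frac12+\frac{0.763}{\sqrt d}$ [DMS] and $\frac{2\log d}d$ for large $d$. Part (d) proves the Kunisky–Yu prediction for SoS up to linear degree. For example, the graphs of [KY, NRT] give Max-Cut values of at least $17/18$ for $d=3$ and $113/124$ for $d=4$.

**Theorem 3.** Let $G\sim G(n,d/n)$ and $\varepsilon>0$. In each part, $\delta>0$ is independent of $n$.

(a) Let $M$ be a reversible Markov matrix on $\Sigma$ whose nontrivial eigenvalues have modulus at most $\theta$, where $d\theta^2<1$. Fix $R$. Whp there is a degree-$\delta n$ pseudo-expectation whose marginal on the radius-$R$ ball, at all but $\varepsilon n$ vertices, is within total variation $\varepsilon$ of the stationary tree-indexed Markov chain with matrix $M$.

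(b) For $d\ge d_0(\varepsilon)$, whp the degree-$\delta n$ value is at least $\frac12+\frac{1-\varepsilon}{\sqrt d}$ for Max-Cut and at least $\frac{2-\varepsilon}{\sqrt d}$ for independent set.

Part (a) says that below the Kesten–Stigum threshold, linear-degree SoS cannot refute that $G$ has a labelling with approximately the local statistics of the stochastic block model. Above the threshold, degree 2 distinguishes the two models [BMR].

We do not make $D_0$ or $\delta$ explicit. The colouring statement allows an $\varepsilon$ fraction of bad edges. Our general lower bound, Theorem 4, allows irregular graphs, signs and any arity, but we prove a matching upper bound only for regular graphs.

## 2. A lifting theorem

Graphs are simple, with maximum degree at most $\Delta$. A *system* on $G$ consists of:

* for each edge $e$, a finite probability space $(\Omega_e,\pi_e)$ of *states*, with $\pi_e>0$;
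* for each vertex $v$, a joint law $\nu_v$ of a label $x_v\in\Sigma$ and states $(\omega_e)_{e\ni v}$, under which each $\omega_e$ has law $\pi_e$.

These are the local marginals of a belief propagation fixed point. For a general CSP, take $G$ to be the factor graph.

Glue the laws $\nu_v$ on the universal cover, making the two sides of each edge independent given its state. This is the *tree process*. On a finite subtree $U$ its law is $\prod_{v\in U}\nu_v/\prod_{e\subset U}\pi_e$. Let $\mu_U$ be the resulting law of the labels. A second system *$t$-dominates* the first if $\mu'_U\ge t^{|U|}\mu_U$ for all $U$.

Let $H_e$ be the mean-zero subspace of $L^2(\pi_e)$. For distinct edges $e,e'$ at $v$, define the *pair operator* $P_{e,e'}:H_{e'}\to H_e$ by
$$\langle f,P_{e,e'}g\rangle=\mathbb E_{\nu_v}f(\omega_e)g(\omega_{e'}).$$

A *dart* is a directed edge, and $\bar a$ is the reverse of the dart $a$. A *path of length $\ell$* is a non-backtracking sequence $\gamma$ of $\ell+1$ consecutive darts. If its edges are $e_0,\dots,e_\ell$, put $P_\gamma=P_{e_0,e_1}\cdots P_{e_{\ell-1},e_\ell}$.

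In the following definitions, $\gamma$ ranges over the paths of length $m$ starting at a dart $a$, and the condition must hold for every $a$. The system is

* *$m$-stable* if $\sum_\gamma\|P_\gamma\|^2\le\frac12$ (the Kesten–Stigum condition);
* *$m$-summable* if $\sum_\gamma\|P_\gamma\|\le\frac12$;
* *$m$-nilpotent* if every $P_\gamma=0$.

Call $G$ *$(\eta,N)$-sparse* if every set $U$ of at most $N$ vertices spans at most $(1+\eta)|U|$ edges.

**Theorem 4.** Given $\Delta,m,k$ and $p,\varepsilon>0$, there are $g,\eta,\delta>0$ with the following property. Let $G$ have girth at least $g$ and be $(\eta,N)$-sparse, with $N\ge g$. Take an $m$-stable system on $G$ whose state probabilities are all at least $p$. Then there is a pseudo-expectation on $\Sigma^V$ of degree at least $\delta N$ whose marginal on every connected set $U$ of at most $k$ vertices is within total variation $\varepsilon$ of $\mu_U$.

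Section 3 proves this for nilpotent systems. Section 4 approximates summable systems by nilpotent ones, and Section 5 approximates stable systems by summable ones. Both approximations enlarge the state spaces and then apply the following lemma.

**Lemma 5.** Let $0<t<1$. Let $\Theta_{e,e'}:H_{e'}\to H_e$ satisfy $\Theta_{e',e}=\Theta_{e,e'}^*$, and let $\theta_{e,e'}(\omega_e,\omega_{e'})$ be its integral kernel, with mean zero in each variable. Suppose that at each vertex $\sum_{\{e,e'\}}\|\theta_{e,e'}\|_\infty\le1-t$. Then there is a system with the same edge laws, with $\nu_v'\ge t\nu_v$, and with pair operators $t(P+\Theta)$. It $t$-dominates the original system.

*Proof.* Fix a label $x_0$ and put
$$\nu_v'=t\nu_v+\Big(1-t+t\sum_{\{e,e'\}}\theta_{e,e'}\Big)\,\delta_{x_0}\otimes\bigotimes_{e\ni v}\pi_e .$$
The added measure is nonnegative, and its one-edge and two-edge marginals are as required. ∎

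We call the case $\Theta=0$ *$t$-noising*: with probability $1-t$, a vertex makes its states independent.

## 3. Nilpotent systems give pseudo-expectations

**Proposition 6.** Let $\eta=1/(32L)$. Let $G$ be $(\eta,N)$-sparse with girth greater than $\max(L,2k/\eta)$, where $N$ is large in terms of $L,k,\Delta$. Every $L$-nilpotent system on $G$ gives a pseudo-expectation of degree $\Omega(\eta^2N/\Delta^2)$ whose marginal is exactly $\mu_U$ on every connected $U$ with $|U|\le k$.

The construction by closures follows [BCK, KMOW], and the expansion is a loop series [CC]. We prove positivity by a continuity argument.

### Closed sets

Let $e(U)$ be the number of edges inside $U$, and put $c(U)=(1+2\eta)|U|-e(U)$. Call $U$ *closed* if $c(W)\ge c(U)$ for all $W\supseteq U$ with $|W|\le N$.

Sparsity gives $c(W)\ge\eta|W|$ for $|W|\le N$, so $\emptyset$ is closed. Minimizing $c$ over supersets of size at most $N$ shows that every set $S$ with $|S|\le N$ lies in a closed set of size at most $2|S|/\eta$.

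If $S$ is connected and $|S|\le k$, the minimizer $W$ induces a forest, by the girth assumption. Then $c(W)\ge1+2\eta|W|\ge c(S)$, so $S$ is itself closed.

In this section $\mathbb E$ denotes expectation under $\bigotimes_e\pi_e$, and degree refers to the edge variables. Let $\psi_v$ be the density of the states under $\nu_v$. Put $\Psi_U=\prod_{v\in U}\psi_v$, and let $\bar U$ be the set of edges meeting $U$. Fix orthonormal bases of the spaces $H_e$. A *monomial* $\chi_T$ is a product of one basis function for each edge of $T$.

**Lemma 7.** Let $U$ be closed, $W\supseteq U$ and $|W|\le N$. Then $\mathbb E[\chi_T\Psi_{W\setminus U}\mid\omega_{\bar U}]$ has degree at most $|T|$. For $T=\emptyset$ it equals $1$.

*Proof.* Factors of $\chi_T$ on $\bar U$ come out of the expectation, so assume $T\cap\bar U=\emptyset$. Since $\mathbb E[\psi_v\mid\omega_e]=1$, the orthogonal decomposition of $\psi_v$ is
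$$\psi_v=1+\sum_{|F|\ge2}\psi_{v,F}.$$
Here $F$ ranges over sets of edges at $v$, and $\psi_{v,F}$ depends only on $F$ and has mean zero in each variable. The function $\psi_{v,\{e,e'\}}$ is the kernel of $P_{e,e'}$.

Expand $\Psi_{W\setminus U}$ and consider a term $\prod_{v\in X}\psi_{v,F_v}$ with nonzero contribution. Form the graph on $X$ with the edges $uv\in F_u\cap F_v$. Every other edge of a set $F_v$ lies in $\bar U$ or in $T$, since otherwise it integrates to zero.

Take a component of this graph, with $q$ vertices and $q-1+b$ edges. Suppose that its sets $F_v$ contain $a$ edges of $\bar U$ and $j$ edges of $T$. Closedness gives
$$a+b-1\le2\eta q.\tag{2}$$
Put $w=a+b+j$. Counting half-edges in the component gives
$$s:=\sum_v(|F_v|-2)\le2b-2+a+j\le2w.\tag{3}$$
So at most $s$ vertices have $|F_v|\ge3$, and they have at most $3s$ half-edges in total.

The vertices with $|F_v|=2$ split into maximal runs, joined by edges outside $T$. A run cannot contain $L$ consecutive vertices, because integrating the edges between them gives the kernel of some $P_\gamma=0$. In particular, by the girth assumption, no run is a cycle. Each end of a run is an edge of $\bar U$, an edge of $T$, or an edge to a vertex with $|F_v|\ge3$. So there are at most $(a+2j+3s)/2\le4w$ runs, and $q\le s+4w(L-1)\le4Lw$.

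Now (2) gives $a+b-1\le w/4$, that is,
$$3(a+b)\le4+j.$$
If $j=0$, then $a+b\le1$, and (3) forces $b=1$ and $a=s=0$. The component is then a cyclic run, which is impossible. So $j\ge1$, and then $a\le j$.

Different components use different edges of $T$. Hence the contribution of the term depends on at most $|T|$ edges of $\bar U$. For $T=\emptyset$, only $X=\emptyset$ contributes. ∎

### Proof of Proposition 6

For $|T|\le\eta N/4$, choose a closed $U$ with $|U|\le N/2$ and $T\subseteq\bar U$, and define
$$\tilde{\mathbb E}\chi_T=\mathbb E[\chi_T\Psi_U].$$
Two choices $U,U'$ give the same value, by Lemma 7 applied to the empty monomial with $W=U\cup U'$. The lemma also gives $\mathbb E\Psi_W=1$ whenever $|W|\le N$.

Let $D=\lfloor\eta^2N/(20\Delta)\rfloor$. We claim that *if every $\psi_v$ is strictly positive, then the form $\tilde{\mathbb E}[fg]$ is nondegenerate on functions of degree at most $D$.*

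Suppose that $f\ne0$ is in the kernel of the form. Choose a monomial $\chi_S$ of $f$ with $|S|$ maximal. Let $Z$ be the set of endpoints of $S$, and let $U\supseteq Z$ be closed with $|U|\le4D/\eta$. For each monomial $\chi_T$ of $f$, choose a closed $W_T\supseteq U$ with $T\subseteq\bar W_T$ and $|W_T|\le10D/\eta^2\le N/2$.

Obtain $f_U$ from $f$ by replacing each $\chi_T$ with $\mathbb E[\chi_T\Psi_{W_T\setminus U}\mid\omega_{\bar U}]$. Since $D+\Delta|U|\le\eta N/4$, every function $h$ of $\omega_{\bar U}$ satisfies
$$\tilde{\mathbb E}[fh]=\mathbb E[\Psi_Uf_Uh].\tag{4}$$
By Lemma 7, $\deg f_U\le D$. Taking $h=f_U$ therefore gives $\mathbb E[\Psi_Uf_U^2]=0$. So $f_U=0$, and (4) vanishes for every $h$.

Now take $h=\chi_S/\Psi_Z$. Then $\tilde{\mathbb E}[\chi_Th]=\mathbb E[\chi_T\chi_S\Psi_{W_T\setminus Z}]$, and $\Psi_{W_T\setminus Z}$ does not involve the edges of $S$. By maximality of $|S|$, this expectation is $1$ for $\chi_T=\chi_S$ and $0$ for every other monomial of $f$. So the coefficient of $\chi_S$ in $f$ is zero, a contradiction. This proves the claim.

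Apply the claim to the densities $1+t(\psi_v-1)$ for $0\le t<1$. They are positive, and their pair operators $tP$ are $L$-nilpotent. The moment matrix is continuous in $t$, equals the identity at $t=0$, and is nonsingular for $t<1$. It is therefore positive semidefinite at $t=1$.

Finally, sample each label $x_v$ from its conditional law under $\nu_v$, as a function of the states at $v$ and an independent seed. For fixed seeds, this substitution multiplies degrees by at most $\Delta$. Averaging over the seeds gives a pseudo-expectation on $\Sigma^V$ of degree $2\lfloor D/\Delta\rfloor$. A connected set $U$ with $|U|\le k$ is closed, so its marginal is $\mu_U$. ∎

## 4. From summable to nilpotent

**Proposition 8.** Given $\Delta,m,p$ and $0<t<1$, there are $L$ and $g$ such that, on graphs of girth at least $g$, every $m$-summable system with state probabilities at least $p$ is $t$-dominated by an $L$-nilpotent system.

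*Proof.* **Step 1: an algebraic approximation.** A *path kernel* $K$ assigns to each path $\gamma$ an operator $K_\gamma:H_{e_\ell}\to H_{e_0}$. Its *range* is the largest length on which it is nonzero. Define
$$(KK')_\gamma=\sum_{\gamma=\alpha\beta}K_\alpha K'_\beta,\qquad (K^*)_\gamma=(K_{\bar\gamma})^*,$$
where $\beta$ starts with the last dart of $\alpha$, and $\bar\gamma$ is the reversed path. Let $\|K\|$ be the larger of $\sup_a\sum_{\gamma\text{ from }a}\|K_\gamma\|$ and the same quantity for $K^*$. The kernels of finite norm form a Banach algebra.

Regard $P$ as a self-adjoint kernel supported on length one. Then $\|P^\ell\|\le\Delta^m2^{-\lfloor\ell/m\rfloor}$. Put $J=-\sum_{\ell=1}^{\ell_0}P^\ell/(2\ell)$, so that $e^{2J}\to1-P$ as $\ell_0\to\infty$.

If the girth exceeds $\ell_0$, we can colour the darts with boundedly many colours so that the first and last darts of every path of length $1,\dots,\ell_0$ have different colours. Let $J_i$ be the part of $J$ on paths that start with colour $i$. Then $J_i^2=0$. Hence
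$$K=\Big(\prod_i(1+J_i/s)\Big)^s$$
has bounded range, and so does its inverse. By the Lie–Trotter formula, $K\to e^J$ as $s\to\infty$. All these estimates are uniform over the systems in question.

So for any $\zeta>0$ we can write
$$1-P-\Xi=K^*K,\qquad \Xi=\Xi^*,\qquad\|\Xi\|\le\zeta.\tag{5}$$
Here $\Xi$ vanishes on length zero, and both $\Xi$ and $(K^*K)^{-1}$ have range at most $\ell_1=\ell_1(\Delta,m,\zeta)$. We take $g>\max(\ell_0,\ell_1)+1$.

**Step 2: realizing $\Xi$.** Let $(f_{e,i})_i$ be an orthonormal basis of $H_e$. For each path $\gamma$ of length between $2$ and $\ell_1$ and each matrix entry $\Xi_\gamma(i,j)$, introduce a uniform sign $\xi(\gamma,i,j)=\xi(\bar\gamma,j,i)$. Store a copy of it on each inner edge $e_1,\dots,e_{\ell-1}$ of $\gamma$.

At each vertex, let copies of the same sign agree and let distinct signs be independent. This defines an auxiliary system, with mean-zero spaces $W_e$. Its pair operator $Q_{e,e'}$ keeps a product of signs if all of them are stored on both edges, and kills it otherwise. Thus $Q^{\ell_1}=0$.

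Choose numbers $u(\gamma,i,j)$ of modulus $|\Xi_\gamma(i,j)|^{1/2}$ with $u(\gamma,i,j)\,u(\bar\gamma,j,i)=\Xi_\gamma(i,j)$. For adjacent edges $e,e'$, define the Riesz product
$$b_{e,e',i}=\sigma\,\mathrm{Im}\prod_{\gamma,j}\Big(1+\sqrt{-1}\,u(\gamma,i,j)\,\xi(\gamma,i,j)/\sigma\Big)\in W_{e'}.$$
Here $\gamma$ ranges over the paths that begin with $e,e'$, and $\sigma^2=\sum_{\gamma,j}u(\gamma,i,j)^2\le\zeta/p$. (Put $b=0$ if $\sigma=0$.) Then $|b_{e,e',i}|\le2\sigma$, and the coefficient of the single sign $\xi(\gamma,i,j)$ is $u(\gamma,i,j)$.

Define $\Gamma_{e,e'}:W_{e'}\to H_e$ by $\Gamma_{e,e'}h=\sum_i\langle b_{e,e',i},h\rangle f_{e,i}$. Let $\gamma$ have length $\ell\ge2$. The $(i,j)$ entry of $(\Gamma Q^{\ell-2}\Gamma^*)_\gamma$ is the inner product of $b_{e_0,e_1,i}$ and $b_{e_\ell,e_{\ell-1},j}$, restricted to products of signs stored on all inner edges of $\gamma$.

For $\ell>\ell_1$ there are no such signs. Otherwise, such a sign that occurs in both functions belongs to a path that begins with $e_0,\dots,e_{\ell-1}$ and ends with $e_{\ell-1},e_\ell$. It must be $\xi(\gamma,i,j)$, so the entry equals $\Xi_\gamma(i,j)$. Writing $\Xi_1$ for the length-one part of $\Xi$, we obtain
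$$\Xi_1+\Gamma(1-Q)^{-1}\Gamma^*=\Xi.\tag{6}$$

Take the independent product of the two systems, and put $\Theta=\Xi_1+\Gamma+\Gamma^*$. Its integral kernels are bounded by $O_p(\sqrt\zeta)$, independently of $\ell_1$. So Lemma 5 applies when $\zeta$ is small.

The mean-zero space of the product is $(H_e\oplus W_e)\oplus(H_e\otimes W_e)$. On it the new pair operators are $t$ times
$$P'\oplus(P\otimes Q),\qquad P'=\begin{pmatrix}P+\Xi_1&\Gamma\\ \Gamma^*&Q\end{pmatrix}.$$
The second summand is nilpotent because $Q$ is. By (5) and (6), the Schur complement of $1-Q$ in $1-P'$ is $K^*K$. Block inversion shows that $(1-P')^{-1}$ has range at most $3\ell_1$. As a formal series graded by length, this inverse is $\sum_\ell(P')^\ell$. Hence $(P')^\ell=0$ for $\ell>3\ell_1$. ∎

## 5. From stable to summable

**Proposition 9.** Given $\Delta,m,p$ and $0<t<1$, there are $m'$ and $p'>0$ such that every $m$-stable system with state probabilities at least $p$ is $t^2$-dominated by an $m'$-summable system with state probabilities at least $p'$.

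The idea is as follows. The covariance of the tree process is the inverse of a nearest-neighbour operator $\Lambda$. We adjoin a Gaussian field so that the joint inverse covariance is nearly $\mathrm{diag}(\Lambda,\Lambda^{-1})$. This is exponentially close to a polynomial matrix of determinant one, whose inverse has finite range. A tiny perturbation therefore removes all long-range linear correlations. The remaining correlations are products of two square-summable ones.

*Proof.* We work on the universal cover. Every construction commutes with deck transformations, once bases are chosen on one lift of each edge, so it descends to $G$. Constants depend only on $\Delta,m,p,t$. The parameter $r$ is a large multiple of $6$. Let $B(e)$ be the set of edges within line-graph distance $r$ of $e$.

**Step 1: the covariance.** Replace the system by its $t$-noising, which is still $m$-stable. Let $\mathcal H=\bigoplus_eH_e$ be the $\ell^2$ direct sum. For finitely supported $f\in\mathcal H$, put $X(f)=\sum_ef_e(\omega_e)$ under the tree process.

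Root the cover at a vertex. Let $g_e=\sum_{e'}P_{\gamma(e,e')}f_{e'}$, where $e'$ ranges over $e$ and its descendants and $\gamma(e,e')$ is the path between them. The numbers $w_\ell=\sup_a\sum_\gamma\|P_\gamma\|^2$, summed over paths of length $\ell$ from $a$, are submultiplicative, and $w_m\le\frac12$. Cauchy–Schwarz at each depth gives
$$\|g\|\le\sum_\ell\sqrt{w_\ell}\,\|f\|=O(\|f\|).$$

Let $D_v$ be the sum of $g_e(\omega_e)$ over the child edges of $v$, minus its conditional expectation given the state of the parent edge. Telescoping gives $X(f)=\sum_vD_v$. The $D_v$ are martingale differences in breadth-first order, so $\mathrm{Var}\,X(f)\le\Delta\|g\|^2=O(\|f\|^2)$.

Also $\mathrm{Var}\,X(f)\ge(1-t)^2\|f\|^2$, because an edge with both endpoints noised is independent of all other edges.

Every configuration of states at a vertex has probability at least $(1-t)p^\Delta$, so $\|D_v\|_\infty=O(\|D_v\|_2)$. Azuma's inequality then gives
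$$\Pr(|X(f)|>y)\le2e^{-cy^2}\quad\text{whenever }\mathrm{Var}\,X(f)=1.\tag{7}$$

The covariance operator $\mathsf C$ of $X$ on $\mathcal H$ is thus bounded and invertible. Let $\mathsf C_v$ be its compression to the edges at $v$. Then
$$\Lambda:=\mathsf C^{-1}=\sum_v\mathsf C_v^{-1}-I.$$
To check this, take $f\in H_{e_0}$, and let $e(v)$ be the edge at $v$ nearest to $e_0$. By the Markov property, $\mathsf C_v^{-1}$ sends the restriction of $\mathsf Cf$ to its single component on $e(v)$. Every edge occurs once as $e(v)$, except $e_0$, which occurs twice. So $\sum_v\mathsf C_v^{-1}\mathsf Cf=\mathsf Cf+f$.

Hence $\Lambda$ couples only equal or adjacent edges. Its spectrum lies in a fixed compact interval $\mathcal I\subset(0,\infty)$.

**Step 2: a polynomial matrix of determinant one.** Let $u(z)$ and $w(z)$ be the Taylor polynomials of degree $r/6$ of $z^{1/2}$ and $z^{-1/2}$ at the midpoint of $\mathcal I$. Their errors on $\mathcal I$ are $O(e^{-cr})$. As in Whitehead's lemma,
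$$S=\begin{pmatrix}1&u\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-w&1\end{pmatrix}\begin{pmatrix}1&u\\0&1\end{pmatrix}=\begin{pmatrix}0&z^{1/2}\\-z^{-1/2}&0\end{pmatrix}+O(e^{-cr}).$$
Put $F_0=\mathrm{diag}(z,w^2)$ and $F_1=SS^{\mathsf T}$. On $\mathcal I$ they are uniformly positive definite and differ by $O(e^{-cr})$. Since $\det F_1=1$, each of $F_0,F_1,F_1^{-1}$ is a polynomial matrix of degree at most $r$.

On $\mathcal H^2=\mathcal H\oplus\mathcal H$ define two inner products,
$$[f,g]_i=\langle f,F_i(\Lambda)^{-1}g\rangle,\qquad i=0,1.$$

**Step 3: small separating subspaces.** For a dart $a$ on $e$, let $E_a$ be the set of edges strictly ahead of $a$. Define
$$Z_a=\{\varphi\in\mathcal H:\Lambda^j\varphi\text{ is supported on }E_a\text{ for }0\le j\le r\},\qquad V_e=(Z_a+Z_{\bar a})^\perp.$$

A vector $\varphi$ lies in $Z_a+Z_{\bar a}$ exactly when $\varphi_e=0$ and its restrictions $\varphi_\pm$ to the two sides of $e$ satisfy $(\Lambda^j\varphi_\pm)_e=0$ for $1\le j\le r$. This holds for every $\varphi$ that vanishes on $B(e)$. So $V_e$ contains $H_e$, is supported on $B(e)$, and has dimension $O(r)$.

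Let $\Pi^i_e$ be the projection onto $V_e^2=V_e\oplus V_e$ that is orthogonal for $[\cdot,\cdot]_i$. We claim that if $e$ lies on the path from $e'$ to $e''$, then
$$[f,g]_i=[\Pi_e^if,g]_i\qquad\text{for }f\in V_{e'}^2,\ g\in V_{e''}^2.\tag{8}$$

Let $a$ be the dart on $e$ in the direction of the path. The spaces $Z_a$ shrink as $a$ moves forward, so $f\perp Z_a^2$ and $g\perp Z_{\bar a}^2$ in $\ell^2$. By the definition of the projection,
$$f-\Pi_e^if=F_i(\Lambda)(\varphi+\varphi')\qquad\text{for some }\varphi\in Z_a^2,\ \varphi'\in Z_{\bar a}^2.$$
Take the $\ell^2$ inner product with $\varphi$. The left side gives zero, and $F_i(\Lambda)\varphi'$ is supported on $E_{\bar a}$. Hence $\langle F_i(\Lambda)\varphi,\varphi\rangle=0$, so $\varphi=0$. Then $[f-\Pi_e^if,g]_i=\langle\varphi',g\rangle=0$, which proves (8).

For adjacent edges, let $T^i_{e,e'}$ be the restriction of $\Pi_e^i$ to $V_{e'}^2$. By (8), the product $T^i_\gamma$ is the direct projection between the two ends of $\gamma$. Since $F_1(\Lambda)^{-1}$ has range at most $r$, we get $T^1_\gamma=0$ for lengths above $3r$.

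Write $[f,g]_1=[f,G_eg]_0$ on $V_e^2$. Then $G_e=I+O(e^{-cr})$, and $G_e^{-1/2}$ is an isometry from $[\cdot,\cdot]_0$ to $[\cdot,\cdot]_1$. Put
$$\Theta_{e,e'}=G_e^{1/2}\,T^1_{e,e'}\,G_{e'}^{-1/2}-T^0_{e,e'}.$$
With respect to $[\cdot,\cdot]_0$ we have
$$\Theta_{e',e}=\Theta_{e,e'}^*,\qquad\|\Theta_{e,e'}\|=O(e^{-cr}),\qquad(T^0+\Theta)_\gamma=0\text{ for lengths above }3r.\tag{9}$$

**Step 4: the enlarged system.** Let $Y$ be a centred Gaussian field on $\mathcal H$ with covariance $w(\Lambda)^{-2}$, independent of the tree process. The map $(f,g)\mapsto X(f)+Y(g)$ identifies $(V_e^2,[\cdot,\cdot]_0)$ isometrically with a space $\mathcal P_e$ of random variables.

Give $e$ the new state $(\omega|_{B(e)},Y|_{V_e})$. Give $v$ the joint law of its label and its new states. This is the product of a *ball system* and a Gaussian system, which we discretize in Step 6. By the Markov property, the ball system has the same label process as before. Let $A$ denote the pair operators of the product, and $A^X$ those of the ball system.

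Split the mean-zero functions of the new state orthogonally as $\mathcal M_e\oplus\mathcal R_e$, where
$$\mathcal M_e=\{\text{mean-zero functions of }\omega|_{B(e)}\}\oplus Y(V_e)\supseteq\mathcal P_e.$$
Let $Q$ be the $Y$-block of $T^0$. By Mehler's formula, the Gaussian pair operators act on Hermite polynomials of degree $j$ as the $j$th symmetric power of $Q$. So $A$ preserves the splitting.

On $\mathcal M$, the operator $A_\gamma$ is the direct orthogonal projection between the ends of $\gamma$. This follows from the Markov property for $X$ and from (8) for $Y$. On $\mathcal R$,
$$\|A_\gamma\|\le\|Q_\gamma\|\max(\|Q_\gamma\|,\|A^X_\gamma\|)\le\|Q_\gamma\|^2+\|A_\gamma^X\|^2.$$

For length $\ell>2r$, the Markov property gives $\|A_\gamma^X\|\le\|P_{\gamma'}\|$, where $\gamma'$ is the part of $\gamma$ from $e_r$ to $e_{\ell-r}$. If $f$ ranges over a basis of $V_{e_0}$ for which the $Y(f)$ are orthonormal, then
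$$\|Q_\gamma\|^2=O\Big(\sum_f\big\|(w(\Lambda)^{-2}f)|_{B(e_\ell)}\big\|^2\Big).$$
Each edge lies in $e^{O(r)}$ balls, and $\sup_\ell w_\ell=O(1)$. Summing over the paths of length $\ell$ from any dart therefore gives
$$\sum_\gamma\|A_\gamma|_{\mathcal R}\|\le e^{O(r)},\qquad\text{uniformly in }\ell>2r.\tag{10}$$

**Step 5: nilpotency on $\mathcal M$.** Regard $\Theta_{e,e'}$ as a map $\mathcal P_{e'}\to\mathcal P_e$, extended by zero on $\mathcal P_{e'}^\perp$. We show that $(A+\Theta)_\gamma$ vanishes on $\mathcal M$ for lengths above $7r$.

Fix such a path, and move functions forward along it, using either $A_{e_{i+1},e_i}$ or $(A+\Theta)_{e_{i+1},e_i}$. Let $\mathcal N_i\subseteq\mathcal M_{e_i}$ consist of the functions orthogonal to $\mathcal P_{e_j}$ for all $j\ge i$. We use three facts.

1. A step of $A$ maps $\mathcal N_i$ into $\mathcal N_{i+1}$, because it preserves inner products with all later spaces $\mathcal M_{e_j}$. Also $\Theta$ kills $\mathcal N_i$.
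2. For $h\in\mathcal P_{e_i}$ we have $Ah-T^0h\in\mathcal N_{i+1}$, by (8).
3. Let $h$ be a mean-zero function of $\omega|_{B(e_i)}$, and put $h'=\mathbb E[h\mid\omega_{e_{i+r}}]\in\mathcal P_{e_{i+r}}$. Then $2r$ steps of $A$ applied to $h$ give the same result as $r$ steps applied to $h'$. This holds because $e_{i+r}$ separates $B(e_i)$ from $B(e_{i+2r})$.

By facts 1 and 2, both $A$ and $A+\Theta$ preserve the spaces $\mathcal N\oplus\mathcal P$, and they agree modulo these spaces. So by fact 3, the first $2r$ steps of $A+\Theta$ map $\mathcal M$ into $\mathcal N\oplus\mathcal P$.

On $(\mathcal N\oplus\mathcal P)/\mathcal N$, the map $A+\Theta$ acts as $T^0+\Theta$. By (9), the next $3r+1$ steps land in $\mathcal N$.

An element of $\mathcal N$ has no $Y$-component and has $h'=0$. So the next $2r$ steps kill it.

**Step 6: a finite system.** By Step 5 and (10), there is $m'=O(r)$ such that the operators $t(A+\Theta)$ satisfy the $m'$-summability bound with $\frac14$ in place of $\frac12$. If each operator is changed by at most $\kappa\le1$ in norm, the sum changes by at most $m'(3\Delta)^{m'}\kappa$. So for large $r$, changes of size $O(e^{-cr^2})$ preserve $m'$-summability. We make three modifications.

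*Clipping.* Write the integral kernel of $\Theta$ in orthonormal bases of the spaces $\mathcal P_e$ that consist of variables $X(f)$ and $Y(f)$. Clip each basis variable to $[-r,r]$ and subtract its mean. By (7) and the Gaussian tail bound, this changes $\Theta$ by $O(e^{-cr^2})$. The new kernel is bounded by $O(r^3e^{-cr})$, so it satisfies the hypothesis of Lemma 5 for large $r$.

*Damping.* In each vertex law, replace each Gaussian state $y_e$ by $\sqrt s\,y_e+\sqrt{1-s}\,y_e'$. Here the $y'_e$ are independent copies and $s=1-e^{-r^2}$. This multiplies the part of $A$ of Hermite degree $j$ by $s^j$. It preserves (10), which is all we used about $\mathcal R$, and it changes $A$ on $\mathcal M$ by at most $e^{-r^2}$. Now apply Lemma 5 with the clipped $\Theta$. Its formula does not require finite state spaces.

*Rounding.* Replace each orthonormal Gaussian coordinate by its cell in a fine finite partition of $\mathbb R$ into intervals. This compresses the pair operators by a conditional expectation. Up to an error $s^j$, these operators involve the Gaussian coordinates only through polynomials of degree below $j$ and through the clipped coordinates. These span a space of bounded dimension. So a fine enough partition, chosen independently of the graph, changes the operators by at most $e^{-r^2}$.

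The resulting finite system is $m'$-summable. Its state probabilities are bounded below, by the noising in Step 1. Its vertex laws are at least $t$ times those of the rounded product system, whose label process is that of the noised system. So it $t^2$-dominates the original system. ∎

**Proof of Theorem 4.** Choose $t<1$ with $t^{3k}\ge1-\varepsilon$. Apply Propositions 9, 8 and 6 in that order. The resulting marginals satisfy $\mu'_U\ge(1-\varepsilon)\mu_U$. ∎

## 6. From Ramanujan processes to stable systems

A *homogeneous system* of degree $d$ consists of a finite state space $(\Omega,\pi)$, a $\pi$-preserving involution of $\Omega$, and a law $\nu$ on $\Sigma\times\Omega^d$. We require that $\nu$ is symmetric in the $d$ states and that each state has law $\pi$.

This defines a system on every graph of maximum degree at most $d$. Darts carry states, reversing a dart applies the involution, and $\nu$ is the law of a label and the states of the outgoing darts. At vertices of smaller degree we drop coordinates. The tree process is then a restriction of the one on $\mathbb T_d$, and stability on $\mathbb T_d$ is inherited.

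**Proposition 10.** Let $\mu$ be a Ramanujan process on $\mathbb T_d$, and fix $R$ and $\varepsilon>0$. There is a homogeneous system, $m$-stable for some $m$, whose label law on the radius-$R$ ball is within $\varepsilon$ of that of $\mu$.

*Proof.* For a dart $a$, let $s_k(a)$ be the pair of isomorphism types of the labelled depth-$k$ trees behind and ahead of $a$. Fix a dart. Let $\mathcal E\subseteq L^2(\mu)$ be the closure of the mean-zero functions of its types $s_k$, over all $k$. We use the following operators on $\mathcal E$.

* $J$ reverses the dart.
* $\Pi$ averages over the $d$ darts with the same tail. It is the orthogonal projection onto the closure $\mathcal F$ of the mean-zero local functions of the tail.
* $\Pi_k$ is conditional expectation given $s_k$.

By (1), the operator $\mathcal A=d\,\Pi J\Pi$ on $\mathcal F$ has norm at most $\lambda_d$.

Let $B=J(d\Pi-1)$ be the non-backtracking operator. We follow the Ihara–Bass calculation. For $|z|<1$, the operator $1-zB=(1+zJ)-zdJ\Pi$ is invertible whenever
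$$1-zd\,\Pi(1+zJ)^{-1}J\Pi=\frac{1-z\mathcal A+(d-1)z^2}{1-z^2}$$
is invertible on $\mathcal F$. For real $|\lambda|\le\lambda_d$, both roots of $1-z\lambda+(d-1)z^2$ have modulus $(d-1)^{-1/2}$. So $B$ has spectral radius at most $\sqrt{d-1}$.

Truncating the states at a fixed depth need not preserve this bound, so we truncate at a random depth. This is the device of quasicentral approximate units [Arv]. Put
$$M=\frac1q\sum_{k=R}^{R+q-1}\Pi_k.$$
It commutes with $J$. The operator $\Pi$ maps the range of $\Pi_k$ into that of $\Pi_{k+1}$, so it is block tridiagonal for this filtration. The operator $M$ is scalar on each block, and consecutive scalars differ by at most $1/q$. Hence $\|\Pi M-M\Pi\|\le2/q$.

It follows that $\|(BM)^\ell-B^\ell M^\ell\|\to0$ for each fixed $\ell$ as $q\to\infty$. Given $t<1$, choose $\ell$ with $\|B^\ell\|<(\sqrt{d-1}/t)^\ell$, and then choose $q$ large. Then $BM$ has spectral radius less than $\sqrt{d-1}/t$.

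Give the edges independent uniform depths $k_e\in\{R,\dots,R+q-1\}$. Let the state of a dart $a$ on $e$ be $(k_e,s_{k_e}(a))$. Let $\nu$ be the law of a label and its outgoing states under $\mu$. This is a homogeneous system.

For a mean-zero function $f$ of the state, put $Wf=\frac1q\sum_kf(k,s_k)\in\mathcal E$. Then $WW^*=M$. Since the depths are independent, the pair operator between consecutive darts is $W^*BW/(d-1)$. Its spectral radius is that of $BM/(d-1)$, which is less than $1/(t\sqrt{d-1})$. So after $t$-noising, $(d-1)^\ell\|P_\gamma\|^2\to0$ as the length $\ell$ grows. The noised system is therefore stable.

It remains to compare label laws. Before noising, the label and states at each vertex of the tree process occur together in some labelled tree. By induction on $j\le R$, the depth-$j$ types recorded in the states are the true types of the labelling. So the type of the radius-$R$ ball has the same law as under $\mu$. Both processes are invariant, so the labelled balls have the same law. Noising changes this law by at most $1-t$ times the size of the ball, and we may take $t$ close to $1$. ∎

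## 7. Proofs of the main results

In both random graph models, for each $\eta>0$ there is $\delta'>0$ such that $G$ is whp $(\eta,\delta'n)$-sparse. Indeed, in $G(n,d/n)$ and in the pairing model, the expected number of $s$-sets spanning more than $(1+\eta)s$ edges is at most $(C(s/n)^\eta)^s$ for $s\le\delta'n$. These terms sum to $o(1)$ when $\delta'$ is small.

The expected number of cycles shorter than any fixed $g$ is bounded. So whp deleting $o(n)$ edges makes the girth at least $g$. Proposition 10 and Theorem 4 now give the following.

> $(*)$ Let $\mu$ be a Ramanujan process on $\mathbb T_\Delta$, and fix $R,\varepsilon$. Whp, for every spanning subgraph $G_0\subseteq G$ of maximum degree at most $\Delta$, there is a degree-$\delta n$ pseudo-expectation with this property: at all but $o(n)$ vertices, its marginal on the radius-$R$ ball of $G_0$ is within $\varepsilon$ of the law of $\mu$ on a copy of that ball.

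### Proof of Theorem 1

The value $\mathrm{SoS}_D$ is nonincreasing in $D$. The lower bound is $(*)$ with $G_0=G$ and an optimal $\mu$.

For the upper bound, we pass to the limit in local spectral certificates of the kind used in [NRT]. Friedman's theorem [Fri] says that whp all nontrivial eigenvalues of $G$ have modulus at most $\lambda_d+o(1)$. So if the upper bound fails for every $D_0$, there are $d$-regular graphs $G_j$ such that:

* the nontrivial eigenvalues have modulus at most $\lambda_d+1/j$;
* at least a $1-1/j$ fraction of the radius-$j$ balls are trees;
* some degree-$j$ pseudo-expectation $\tilde{\mathbb E}_j$ has value above $\mathrm{Ram}_d(\Phi)+\varepsilon$.

Pull $\tilde{\mathbb E}_j$ back along a uniformly random covering map $\mathbb T_d\to G_j$, and average over the map. A nonnegative function of finitely many labels is a square. So a subsequence converges to an invariant probability measure $\mu$ with $\mathbb E_\mu\Phi_v\ge\mathrm{Ram}_d(\Phi)+\varepsilon$.

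Define $(\mathcal AF)_v=\sum_{u\sim v}F_u$ on the closure of the local functions in $L^2(\mu)$. Let $h$ be a polynomial that is nonnegative on $[-\lambda_d,\lambda_d]\cup\{d\}$. The adjacency matrix $A_j$ of $G_j$ satisfies $h(A_j)\succeq-o(1)I$.

A local function $F$, evaluated on the cover, gives a vector $\hat F$ of bounded-degree functions indexed by $V(G_j)$. Positivity gives
$$\tilde{\mathbb E}_j[\hat F^{\mathsf T}h(A_j)\hat F]\ge-o(|V(G_j)|).$$
In the limit, $\langle F,h(\mathcal A)F\rangle\ge0$. Thus the spectrum of $\mathcal A$ lies in $[-\lambda_d,\lambda_d]\cup\{d\}$.

An eigenfunction with eigenvalue $d$ agrees almost surely at adjacent vertices. It is therefore measurable with respect to the invariant $\sigma$-algebra $\mathcal J$. For $E\in\mathcal J$ and local $F$, the function $1_E(F-\mathbb E[F\mid\mathcal J])$ is orthogonal to all such eigenfunctions. Hence
$$\big|\mathbb E[1_E\,\mathrm{Cov}(F_u,F_v\mid\mathcal J)]\big|\le\frac{\lambda_d}d\,\mathbb E[1_E\,\mathrm{Var}(F_u\mid\mathcal J)].$$
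Apply this to all $E$ and to the countably many rational-valued $F$. It shows that almost every ergodic component of $\mu$ is Ramanujan. So $\mathbb E_\mu\Phi_v\le\mathrm{Ram}_d(\Phi)$, a contradiction. ∎

### Proof of Corollary 2

We use equitable partitions, as in [BBKMW, KY]. Let $M$ be an irreducible reversible nonnegative integer matrix with row sums $d$. Label $\mathbb T_d$ by giving the root a stationary type, and giving each vertex of type $i$ exactly $M_{ij}$ neighbours of type $j$, arranged uniformly.

This process is invariant. Every local function depends only on the type of the root, and $\mathcal A$ acts as $M$. So the process is Ramanujan when the nontrivial eigenvalues of $M$ lie in $[-\lambda_d,\lambda_d]$. The same then holds for any function of the types. Taking $M$ to be an adjacency matrix proves (d).

(a) Let $\lambda$ be the largest integer with $\lambda\le\lambda_d$ and $\lambda\equiv d\pmod 2$. Take two types, with $(d+\lambda)/2$ neighbours of the opposite type. The nontrivial eigenvalue is $-\lambda$, and the cut fraction is $\frac12+\frac\lambda{2d}$. This gives the lower bound, and it gives equality with the SDP value when $d-1$ is an odd square.

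The upper bound is (1) for $F_v=x_v\in\{\pm1\}$. Equality forces $\sum_{u\sim v}x_u=-\lambda_dx_v$ almost surely. Then $\lambda_d$ is an integer of the same parity as $d$, which means that $d-1$ is an odd square.

(b) Take $\Sigma=\{0,1\}$ and $\Phi_v=x_v\prod_{u\sim v}(1-x_u)$. Substituting $\Phi_v$ for $x_v$ enforces the constraints exactly and loses a factor $d+1$ in degree. Conversely, $\Phi_v=x_v$ under the constraints. So Theorem 1 applies to the constrained program.

For the lower bound, take $M=\begin{pmatrix}0&d\\s&d-s\end{pmatrix}$ with $s=\lfloor\lambda_d\rfloor$. Its nontrivial eigenvalue is $-s$, and the first type has density $s/(d+s)$. For the upper bound, (1) shows that an independent set of density $\alpha$ satisfies $\alpha^2\le\frac{\lambda_d}d\alpha(1-\alpha)$.

(c) Put $s=4k-5$ and $\Delta=(k-1)s$. The $k\times k$ matrix with zero diagonal and all other entries $s$ has nontrivial eigenvalue $-s$, and $s^2\le4(\Delta-1)$. It gives a Ramanujan proper colouring of $\mathbb T_\Delta$. For $d\le\Delta$, statement $(*)$ and the upper bound in Theorem 1 give $\mathrm{Ram}_d=1$.

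Conversely, a Ramanujan proper $k$-colouring of $\mathbb T_d$ has a colour class of density at least $1/k$. By (b), $d\le(k-1)\lambda_d$, so $d<4(k-1)^2$. ∎

### Proof of Theorem 3

(a) We may assume $\theta>0$. Let the state of an edge be the pair of labels at its ends, and take the vertex laws from the Markov chain. Then $\|P_\gamma\|\le\theta^{m-1}$ for paths of length $m$.

Call a dart *bad* if more than $\frac12\theta^{-2(m-1)}$ simple paths of length $m$ start at it. The expected total number of such paths is at most $nd^{m+1}$. So the expected number of bad darts is at most $2nd^2(d\theta^2)^{m-1}$.

Delete the edges that carry bad darts, the edges at vertices of degree above $\Delta$, and one edge from each short cycle. The system on the remaining graph is $m$-stable.

The graph $G$ converges locally in probability to the Poisson Galton–Watson tree. So for large $m,\Delta,k$, whp all but $\varepsilon n$ of its radius-$R$ balls are untouched trees with at most $k$ vertices. Theorem 4 finishes the proof.

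(b) Let $\Delta=\lceil d+d^{2/3}\rceil$. Whp the vertices of degree above $\Delta$, and the edges at them, form a fraction $e^{-\Omega(d^{1/3})}$ of all vertices and edges. Delete these edges, and apply $(*)$ to the processes on $\mathbb T_\Delta$ from Corollary 2(a) and (b).

For independent set, first set $x_v=0$ at the high-degree vertices, and then make the substitution from Corollary 2(b). Since $\Delta=(1+o_d(1))d$, both bounds follow. ∎
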